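\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\chr}{chr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title[Presburger arithmetic with rounded scalar multiplications]
{Presburger arithmetic with rounded scalar multiplications: Sturmian words in every dimension}
\author{Claude}
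\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The common first-order theory of all Sturmian words, with addition, is decidable. In contrast, exact linear inequalities in two independent irrationals make Presburger arithmetic undecidable. We show that the positive result extends to any number of real scalars, provided that their multiples are rounded suitably. For every $d$ and \emph{every} minimal translation of the $d$-dimensional torus, we construct a natural coding on $d+1$ letters which has linear factor complexity and whose cylinders are bounded remainder sets. The complexity and the balance constant are bounded in terms of $d$ alone. Codings with these properties were known for $d=1$ and for almost every translation with $d=2$. Our codings come with an Ostrowski representation in which a single finite automaton recognizes addition, and their common first-order theory is decidable.
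\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $d\ge1$. A vector $\alpha\in(0,1)^d$ is \emph{totally irrational} if $1,\alpha_1,\dots,\alpha_d$ are linearly independent over $\Q$. Equivalently, translation by $\alpha$ on $\T^d=\R^d/\Z^d$ is minimal. A \emph{rounding of slope $\alpha$} is a map $f=(f_1,\dots,f_d):\N\to\N^d$ such that $f(t)-t\alpha$ is bounded. It gives rise to a structure
\[
\NN_f=\bigl((\N_0,+),(\N_1,+),\dots,(\N_d,+);\ f_1,\dots,f_d\bigr),
\]
whose sorts $\N_0,\dots,\N_d$ are copies of Presburger arithmetic, with $f_i:\N_0\to\N_i$. The \emph{increment word} $w$ of $f$ is given by $w_t=f(t+1)-f(t)$.

For $d=1$ and $f(t)=\lfloor t\alpha\rfloor$, the increment word is Sturmian. It has linear factor complexity, it is balanced, and it codes the rotation by $\alpha$. Through the Ostrowski representation, its first-order properties can be decided by automata. This is the mechanism behind the decision procedure for quadratic scalars in~\cite{HNP}. The same paper shows that Presburger arithmetic with coefficients in $\Q(\alpha_1,\alpha_2)$ is undecidable whenever $(\alpha_1,\alpha_2)$ is totally irrational. The proof plays the Ostrowski representations of $\alpha_1$ and $\alpha_2$ against each other. It is natural to ask whether several irrationals can share one well-behaved numeration system. We show that they always can.

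We begin with the words. Let $X$ be the set of bi-infinite words all of whose factors occur in $w$, let $S$ be the shift, and let $[u]\subseteq X$ be the set of words in which $u$ occurs at position~$0$. A set $F\subseteq\T^d$ is a \emph{bounded remainder set} if, for almost every starting point, the number of visits to $F$ in $N$ steps differs from $N\operatorname{vol}(F)$ by at most a constant.

\begin{thm}\label{th:coding}
For every $d\ge1$ there is a constant $C$ with the following property. Every totally irrational $\alpha\in(0,1)^d$ is the slope of a rounding $f$, with $f(0)=0$, whose increment word $w$ satisfies:
\begin{enumerate}
\item[(i)] $w$ has $d+1$ letters, all in $\{0,1\}^d$, and $\|f(t+N)-f(t)-N\alpha\|\le C$ for all $t,N\in\N$;
\item[(ii)] $w$ has at most $CN$ factors of length $N$, for all $N\ge1$;
\item[(iii)] $w$ is uniformly recurrent, and there is a continuous $\pi:X\to\R^d$ with
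\[
\pi(Sy)=\pi(y)+\alpha-y_0,
\]
such that almost every point of $\T^d$ has exactly one preimage under $\pi\bmod\Z^d$;
\item[(iv)] for every factor $u$ of $w$, the set $\pi([u])$ is the closure of its interior, its boundary has measure zero, and its image in $\T^d$ is a bounded remainder set.
\end{enumerate}
\end{thm}

\noindent Thus $\pi(X)$ is a compact fundamental domain for $\Z^d$, up to null sets, and the translation by $\alpha$ exchanges $d+1$ pieces of it. In the usual terminology, $X$ is a \emph{natural coding} of the translation. Linear growth in (ii) is best possible, since $w$ is aperiodic. For comparison, the coordinatewise floor $\lfloor t\alpha\rfloor$ gives $(N+1)^d$ factors of length~$N$.

Our second result is that these roundings can be added to Presburger arithmetic.

\begin{thm}\label{th:decidable}
For every $d\ge1$ there is a family $\FF_d$ of roundings with totally irrational slopes such that:
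\begin{enumerate}
\item[(a)] every totally irrational $\alpha\in(0,1)^d$ is the slope of some $f\in\FF_d$;
\item[(b)] every $f\in\FF_d$ has properties \textup{(i)--(iv)} of Theorem~\textup{\ref{th:coding}};
\item[(c)] it is decidable whether a first-order sentence holds in $\NN_f$ for all $f\in\FF_d$.
\end{enumerate}
\end{thm}

\noindent The sorts of $\NN_f$ are kept apart, so the maps $f_i$ cannot be composed; see \S\ref{ss:onesort}. On the other hand, the error $C$ can be reduced almost to that of exact rounding.

\begin{cor}\label{cor:main}
\textup{(a)} For $f\in\FF_d$ of slope $\alpha$ and $0<\varepsilon<\frac12$, the structure $\NN_f$ defines a rounding $f'$ with $\|f'(t)-t\alpha\|\le\frac12+\varepsilon$ for all $t$.

\textup{(b)} A sentence that holds in some $\NN_f$ with $f\in\FF_d$ holds in one whose complete theory is decidable, and for which $1,\alpha_1,\dots,\alpha_d$ is a basis of a number field. The slopes of such $f$ are dense in $(0,1)^d$.
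\end{cor}

\subsection{Previous results}
Hieronymi~\cite{Hie} used Ostrowski representations to prove that $(\R,<,+,\Z,\alpha\Z)$ has a decidable theory for quadratic $\alpha$. Hieronymi, Nguyen and Pak~\cite{HNP} studied the complexity of the corresponding integer sentences. Baranwal, Schaeffer and Shallit~\cite{BSS} found an adder which works for all Ostrowski systems. With it, Hieronymi, Ma, Oei, Schaeffer, Schulz and Shallit~\cite{HMO} proved that the common theory of the structures $(\N,+,w)$, with $w$ Sturmian, is decidable. That theorem is the closest predecessor of Theorem~\ref{th:decidable}. For two independent irrationals, exact formulations are undecidable by Hieronymi and Tychonievich~\cite{HTy} and by \cite[Theorem~7.1]{HNP}. Algebraic scalars can be treated up to a bounded error by Pisot numeration systems~\cite{BH}, but this covers only countably many slopes.

The search for analogues of Sturmian words for translations of $\T^d$ goes back to Rauzy~\cite{Rau}, who showed that the Tribonacci word is a natural coding of a translation of $\T^2$. The obvious candidates for other translations, the Arnoux--Rauzy words, need not be balanced~\cite{CFZ}. Chevallier~\cite{Ch1} treated certain non-algebraic translations of $\T^2$. Berth\'e, Steiner and Thuswaldner~\cite{BST} and Pytheas Fogg and No\^us~\cite{PN} obtained codings of complexity $2N+1$ for almost every translation of $\T^2$. The paper~\cite{BST} also gives bounded remainder sets at all scales, for almost every translation of $\T^2$ and of $\T^3$. These results need a continued fraction algorithm with negative second Lyapunov exponent. Numerical evidence indicates that the classical algorithms lose this property in high dimension~\cite{BST2}. We know of no earlier construction with properties (ii)--(iv) that covers every translation for some $d\ge2$, or almost every translation for all $d$.

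\subsection{Proofs outline}
As in~\cite{BST,PN}, the word $w$ is the limit of a sequence of substitutions given by a continued fraction algorithm. We design the algorithm so that one quantity controls everything, namely the number of swaps of adjacent letters needed to turn the image of $pq$ into the image of $qp$. When the substitutions are built from Christoffel words, this number is governed by the $2\times2$ minors of their matrices (Section~\ref{sec:prelim}).

The main difficulty is that $\alpha$ may stay close to rational subspaces for a very long time, so that no bounded step contracts all directions. In Section~\ref{sec:construction} we use the Hermite normal form of the nearby relations to choose a step which decreases a weighted sum of swap counts, even in this case. Compactness leaves finitely many steps, and a single unbounded partial quotient between consecutive steps. Balance and linear complexity follow (Section~\ref{sec:balance}). In Section~\ref{sec:coding} we show that two words over the same point of the torus differ by a density zero set of swaps, which gives (iii). Section~\ref{sec:decidability} constructs the automata.

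Several ingredients are borrowed. Comparing the images of $pq$ and $qp$ is the idea of the balanced pair method, see~\cite{SS}. Minors are a standard measure of convergence for continued fraction algorithms, see~\cite{Lag}. Projecting a lattice along a best approximation is also standard, see~\cite{Ch2}. Our numeration follows Dumont and Thomas~\cite{DT}, with partial quotients written in binary as in~\cite{HMO}.

\subsection*{Notation}
Throughout, $n=d+1$ and $\|\cdot\|$ is the maximum norm. For $v\in\R^n$ let $s(v)=v_1+\dots+v_n$ and $\hat v=v/s(v)$. Put
\[
\Delta=\{v\in\R^n_{\ge0}:s(v)=1\},\qquad E=\{v\in\R^n:s(v)=0\},\qquad (v\wedge v')_{pq}=v_pv'_q-v_qv'_p.
\]
Words are over the alphabet $\{1,\dots,n\}$. The \emph{content} $\ab(u)\in\N^n$ of a word $u$ counts its letters. Unless stated otherwise, $C$ and implied constants depend only on $d$, and $C$ may change from line to line.

\section{Unimodular cones and Christoffel words}\label{sec:prelim}

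\subsection{Unimodular cones around a ray}
We use two standard facts.

\begin{fact}[reduced bases, see \cite{LLL}]\label{f:reduced}
Every lattice of rank $r\le n$ in $\R^n$ has a basis $h_1,\dots,h_r$ such that $\max_i\|h_i\|$ is at most $C$ times the last successive minimum, and $\sum_i|\theta_i|\,\|h_i\|\le C\|\sum_i\theta_ih_i\|$ for all real $\theta_i$.
\end{fact}

\begin{fact}[{unimodular refinement of fans, see \cite[\S2.6]{Ful}}]\label{f:fan}
For all $r\ge1$ and $\varepsilon>0$, the space $\R^r$ is a union of finitely many cones of angular diameter less than $\varepsilon$, each spanned by a basis of $\Z^r$.
\end{fact}

For $z\in\Delta$, let $V_z$ be the smallest rational subspace containing $z$, and let $\Gamma_z=V_z\cap\Z^n$. By Kronecker's theorem, every half-line $\{tz:t\ge t_0\}$ is dense in $V_z/\Gamma_z$.

\begin{lem}\label{lem:cone}
For all $z\in\Delta$ and $\delta>0$ there is a basis $(v_j)$ of $\Gamma_z$ such that $z=\sum_jy_jv_j$ with all $y_j>0$, and
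\[
\|v_j-s(v_j)z\|\le\delta,\qquad 1\le s(v_i)\le C\,s(v_j)\qquad\text{for all }i,j.
\]
\end{lem}

\begin{proof}
If $\dim V_z=1$, take the primitive vector on the ray through $z$. Assume $\dim V_z\ge2$. Write $\pr_g(v)=v-\frac{s(v)}{s(g)}g$ for the projection to $E$ along $g$. The map $\pr_z$ is injective on $\Gamma_z$, with dense image in $V_z\cap E$.

For large $T$, choose a nonzero $g\in\Gamma_z$ with $0\le s(g)\le T$ that minimizes $\|\pr_zg\|$. Then $g$ is primitive. As $T\to\infty$ we have $\pr_zg\to0$, hence $s(g)\to\infty$ and $\pr_g\to\pr_z$. So the last successive minimum of the lattice $\pr_g\Gamma_z$ tends to $0$. Let $(h_i)$ be a basis of this lattice as in Fact~\ref{f:reduced}. Then $\max_i\|h_i\|\to0$.

Choose $g_i=h_i+\mu_ig\in\Gamma_z$ with $|\mu_i|\le\frac12$. We have $|s(g_i)|\le T$ and $h_i=\pr_zg_i-\mu_i\pr_zg$, so the choice of $g$ gives $\|h_i\|\ge\frac12\|\pr_zg\|$. Therefore
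\[
g=s(g)z+\sum_i\theta_ih_i\qquad\text{with }|\theta_i|\le C.
\]
It follows that the change of coordinates between the basis $(g,g_1,g_2,\dots)$ of $\Gamma_z$ and the basis $(s(g)z,h_1,h_2,\dots)$ of $V_z$ is bounded by $C$ in both directions.

Apply Fact~\ref{f:fan} in the first coordinates, with a small $\varepsilon$ depending only on $d$. Let $(v_j)$ span a cone that contains $z$. All coefficients $y_j$ are positive, by minimality of $V_z$. In the second coordinates, the $v_j$ have norms between $1/C$ and $C$, and make angles at most $\pi/4$ with $(1,0,\dots,0)$. Hence $s(g)/C\le s(v_j)\le Cs(g)$ and $\|\pr_zv_j\|\le C\max_i\|h_i\|$. Now take $T$ large.
\end{proof}

\subsection{Swapping letters}
Let $u,u'$ be words with the same content. Match the $i$-th occurrence of each letter in $u$ with its $i$-th occurrence in $u'$. For $p\ne q$, let $\inv_{pq}(u,u')$ be the number of pairs, formed by an occurrence of $p$ and an occurrence of $q$, that appear in opposite orders in $u$ and $u'$. Then
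\[
\dist(u,u')=\sum_{p<q}\inv_{pq}(u,u')
\]
is the least number of swaps of adjacent letters that turn $u$ into $u'$. Bubble sort achieves this with exactly $\inv_{pq}(u,u')$ swaps of $p$ and $q$. So for every substitution $\tau$,
\begin{equation}\label{eq:subadd}
\dist(\tau(u),\tau(u'))\le\sum_{p<q}\inv_{pq}(u,u')\,\dist(\tau(pq),\tau(qp)).
\end{equation}

For $v\in\N^n$, define the \emph{Christoffel word} $\chr(v)$ as follows. Place a letter $p$ at each of the times $i/v_p$ with $0\le i<v_p$. Read the letters in order of time, taking smaller letters first in case of a tie. This word has content $v$.

\begin{lem}\label{lem:chr}
If $u,u'$ have contents $v,v'$, then $\inv_{pq}(uu',u'u)\ge|(v\wedge v')_{pq}|$. Equality holds if $u=\chr(v)$ and $u'=\chr(v')$.
\end{lem}

\begin{proof}
Let $p<q$. Count the pairs in which a $p$ precedes a $q$. The count for $uu'$ minus the count for $u'u$ is $(v\wedge v')_{pq}$. This is also the number of inversions counted with signs, which proves the inequality.

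For equality, we show that all inversions have the same sign. This is clear if $v_p=0$ or $v'_p=0$. Otherwise, number the occurrences of $p$ from $0$. In $\chr(v)$, occurrence $i$ is preceded by $\lceil iv_q/v_p\rceil$ letters $q$. So in $uu'$ it is preceded by $\lceil F(i)\rceil$ letters $q$, where the graph of $F$ is the broken line with steps $(v_p,v_q)$ and $(v'_p,v'_q)$. For $u'u$ we get $\lceil G(i)\rceil$, with the steps in the other order. The two graphs bound a parallelogram, so $F\le G$ everywhere or $G\le F$ everywhere.
\end{proof}

\begin{lem}\label{lem:close}
Let $u,u'$ have content $v$. Suppose that any two prefixes of $u$ and $u'$ of equal length have contents at distance at most $K\in\N$. Then
\[
\inv_{pq}(u,u')\le(2K+1)^2(v_p+v_q+1).
\]
\end{lem}

\begin{proof}
Suppose the $i$-th $p$ and the $j$-th $q$ form an inversion, say with this $p$ first in $u$. Let $t$ be the position of the $j$-th $q$ in $u$, and $t'$ the position of the $i$-th $p$ in $u'$. Consider the prefix of $u$ of length $\min(t,t')$.

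If $t'\le t$, the prefix of $u'$ of length $t'$ has $i$ letters $p$ and at least $j$ letters $q$, while that of $u$ has at most $j$ letters $q$. If $t<t'$, the prefix of $u$ of length $t$ has $j$ letters $q$ and at least $i$ letters $p$, while that of $u'$ has fewer than $i$ letters $p$. In both cases $(i,j)$ is within distance $K$ of the pair of $p$- and $q$-counts of a prefix of $u$. There are $v_p+v_q+1$ such pairs.
\end{proof}

\section{Continued fractions: Construction}\label{sec:construction}

\subsection{One step}
\begin{defi}
Let $1\le b\le d$. A nonnegative matrix $M\in\mathrm{GL}_n(\Z)$ is a \emph{$b$-matrix} if there is a set $J$ of rows, with $\min J=b$ and $n\in J$, such that:
\begin{itemize}
\item every row $p\in J$ has only positive entries;
\item every row $p\notin J$ has a single nonzero entry, equal to $1$, in a column $j(p)$, where $j(p)=p$ for $p<b$ and $j(p)<p$ for $p>b$.
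\end{itemize}
\end{defi}

\noindent All column sums of a $b$-matrix are at least $2$, and the map $p\mapsto j(p)$ is injective.

Put $W=2^{n+4}$. For nonzero $x,z\in\R^n_{\ge0}$ define the weights
\[
c_p(x)=W^p\bigl(2-\sqrt{\hat x_p}\,\bigr),\qquad
c^b_p(z)=\begin{cases}
W^p\bigl(2-\frac54\sqrt{\hat z_p}\,\bigr)&\text{if }p<b,\\
0&\text{if }p=b,\\
W^p/2&\text{if }p>b.
\end{cases}
\]
We look for $b$-matrices such that, with $z=Mx$,
\begin{equation}\label{eq:key}
\sum_{i\ne j}\bigl|M_{pi}M_{qj}-M_{pj}M_{qi}\bigr|\,c_i(x)\,x_j\ \le\ c^b_p(z)\,z_q+c^b_q(z)\,z_p\qquad\text{for all }p\ne q.
\end{equation}
The following lemma is the core of the paper.

\begin{lem}\label{lem:step}
Let $b\le d$, and let $z^*\in\Delta$ satisfy $z^*_1=\dots=z^*_{b-1}=0$, $z^*_b>0$ and $z^*_n>0$. There are an open ball $O\subseteq\Delta$ around $z^*$ and finitely many $b$-matrices such that:
\begin{enumerate}
\item[(a)] for every $z\in O$, one of these matrices $M$ has the property that $M^{-1}z$ is nonnegative and its last coordinate is the largest;
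\item[(b)] each of these matrices satisfies \eqref{eq:key} for all nonzero $x\ge0$ with $\widehat{Mx}\in O$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J=\{p:z^*_p>0\}$.

\smallskip\noindent\emph{The relations.} Let $u_1,\dots,u_r$ be the basis in Hermite normal form of the lattice of integer linear forms vanishing at $z^*$. Thus the last nonzero coefficient of $u_j$ is positive and has index $i_j$, where $i_1<\dots<i_r$, and
\[
0\le u_l(e_{i_j})<u_j(e_{i_j})\qquad\text{for }l>j.
\]
We allow $r=0$. For $p\notin J$, the $p$-th coordinate form lies in this lattice. By the inequalities above it is one of the basis elements, say $u_{j(p)}$. In particular $i_j=j$ for $j<b$. The index $b$ is not among the $i_j$, since $z^*_b$ is the first nonzero coordinate of $z^*$. Hence
\begin{equation}\label{eq:pivot}
i_j>j\qquad\text{for }j\ge b.
\end{equation}

Let $\bar v_j$ be the real vector supported on $\{i_1,\dots,i_r\}$ with $u_l(\bar v_j)=1$ for $l=j$ and $0$ otherwise. The matrix $(u_l(e_{i_j}))_{l,j}$ is the product of a lower unitriangular matrix with entries in $[0,1]$ and a diagonal matrix with positive integer entries. Its inverse is therefore lower triangular, with entries of absolute value at most $2^n$. So $\|\bar v_j\|\le2^n$, and $\bar v_j$ is supported on $\{i_j,\dots,i_r\}$. By \eqref{eq:pivot}, if $p\in J$ and $(\bar v_j)_p\ne0$, then $p>b$ and $p>j$. The choice of $W$ now gives
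\begin{equation}\label{eq:lift}
\sum_{j\le r}2W^j\,|(\bar v_j)_p|\le\tfrac12c^b_p(z^*)\qquad\text{for }p\in J.
\end{equation}

\smallskip\noindent\emph{The matrices.} The map $(u_1,\dots,u_r):\Z^n\to\Z^r$ is onto, with kernel $\Gamma_{z^*}$. Fix a small $\delta>0$. For each $j\le r$ and each sign, Kronecker's theorem gives an integer vector $v_j^\pm\in\pm\bar v_j+V_{z^*}$ within distance $\delta$ of $\pm\bar v_j+tz^*$, with $t$ so large that its coordinates in $J$ are positive. Next choose a basis $v_{r+1},\dots,v_n$ of $\Gamma_{z^*}$ by Lemma~\ref{lem:cone}, with a tolerance $\delta'$ that is small in terms of all the $v_j^\pm$. These vectors are positive on $J$ and zero elsewhere.

Our matrices have columns $v_1,\dots,v_n$. For $j\le r$ we take $v_j\in\{v_j^+,v_j^-\}$, with the sign $+$ whenever $i_j\notin J$. The last $n-r$ columns are taken in any order. Each such matrix is unimodular, and by \eqref{eq:pivot} it is a $b$-matrix.

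We have $M^{-1}z^*=(0,\dots,0,y_{r+1},\dots,y_n)$ with all $y_j>0$. For any $z\in\Delta$, the first $r$ coordinates of $M^{-1}z$ are $\pm u_j(z)$, and an allowed choice of signs makes them nonnegative. If $z$ is close to $z^*$, the other coordinates are positive and larger. Ordering the last columns suitably gives (a).

\smallskip\noindent\emph{The inequality for $p\notin J$.} By homogeneity, assume $z=Mx\in\Delta$. We claim that
\begin{equation}\label{eq:gap}
c^b_p(z)-c_{j(p)}(x)\ge\sqrt{z_p}\qquad\text{for }p\notin J.
\end{equation}
If $p<b$, then $x_p=z_p$ and $s(x)\le\frac12$, so the left side is at least $W^p(\sqrt2-\frac54)\sqrt{z_p}$. If $p>b$, it is at least $W^p/2-2W^{p-1}\ge1$. This proves \eqref{eq:gap}.

Since row $p$ is a unit vector, the left side of \eqref{eq:key} is at most
\[
c_{j(p)}(x)\,z_q+z_p\sum_iM_{qi}\,c_i(x).
\]
If $q\notin J$, the last sum is $c_{j(q)}(x)$, and \eqref{eq:key} follows from \eqref{eq:gap}. If $q\in J$, the last sum is bounded in terms of $M$. Near $z^*$, the coordinate $z_q$ is bounded below and $z_p$ is small. So the second term is at most $\sqrt{z_p}\,z_q$ once $O$ is small, and \eqref{eq:key} again follows from \eqref{eq:gap}. The case $q\notin J$ is symmetric.

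\smallskip\noindent\emph{The inequality for $p,q\in J$.} At $z^*$ the right side of \eqref{eq:key} is positive, since one of $p,q$ exceeds $b$. By continuity, it suffices to prove strict inequality at $z^*$. There the left side is at most
\[
\sum_{i=1}^n2W^i\sum_{j>r}y_j\,|(v_i\wedge v_j)_{pq}|.
\]
We have $\sum_{j>r}y_js(v_j)=1$, and $v_j=s(v_j)z^*+O(\delta')$ for $j>r$. For $i>r$ the inner sum is $O(\delta')$, because $s(v_i)\le Cs(v_j)$. For $i\le r$ it is at most
\[
|(v_i\wedge z^*)_{pq}|+O(\delta'\|v_i\|)\le|(\bar v_i)_p|\,z^*_q+|(\bar v_i)_q|\,z^*_p+O(\delta+\delta'\|v_i\|).
\]
By \eqref{eq:lift}, the left side of \eqref{eq:key} is thus at most half the right side, plus an error. The error is as small as we wish if we choose first $\delta$ and then $\delta'$ small.
\end{proof}

\subsection{Expansions}\label{ss:expansions}
We choose thresholds $\eta_d\ge\dots\ge\eta_1>0$ in this order, starting with $\eta_d=1/(3d)$. Given $\eta_b$, consider the compact set
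\[
\{z\in\Delta:\ z_1=\dots=z_{b-1}=0,\ z_b\ge\eta_b,\ z_n\ge\eta_b\}.
\]
Select finitely many balls $O$ from Lemma~\ref{lem:step} such that the concentric open balls of half the radius cover it. By compactness, these half balls also cover
\begin{equation}\label{eq:region}
\{z\in\Delta:\ z_1,\dots,z_{b-1}\le3\eta_{b-1},\ z_b\ge\eta_b,\ z_n\ge\eta_b\}
\end{equation}
if $\eta_{b-1}$ is small enough. For $b=1$ there is nothing more to choose.

Let $\TT$ be the finite set of all triples $(b,M,O)$, where $O$ is a selected ball and $M$ is one of its matrices. Let $L$ be the largest column sum of these matrices, and let $2\varepsilon_0$ be the smallest radius. These data depend only on $d$.

For $m\in\N$, let $R_{b,m}$ be the matrix of the map $z\mapsto z+mz_be_n$.

\begin{defi}
A \emph{directive sequence} is a sequence $(m_k,b_k,M_k,O_k)_{k\ge0}$ with $m_k\in\N$ and $(b_k,M_k,O_k)\in\TT$. Put $A_k=R_{b_k,m_k}M_k$. The sequence is an \emph{expansion} of $x\in\Delta$ if $b_k=1$ for infinitely many $k$, and the vectors defined by
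\[
x^{(0)}=x,\qquad x^{(k)}=R_{b_k,m_k}z^{(k)},\qquad z^{(k)}=M_kx^{(k+1)}
\]
are nonnegative and satisfy $\hat z^{(k)}\in O_k$.
\end{defi}

\noindent The tail of an expansion from index $k$ is an expansion of $\hat x^{(k)}$. If we also replace $m_k$ by $0$, it becomes an expansion of $\hat z^{(k)}$. Since row $b_k$ of $M_k$ is positive,
\begin{equation}\label{eq:zb}
\hat z^{(k)}_{b_k}\ge1/L.
\end{equation}

\begin{prop}\label{prop:exist}
Let $x\in\Delta$ have $\Q$-linearly independent coordinates, the last of which is the largest. Then $x$ has an expansion in which every $O_k$ contains the $\varepsilon_0$-neighbourhood of $\hat z^{(k)}$ in $\Delta$.
\end{prop}

\begin{proof}
Let $y=x_1+\dots+x_d$, and let $b\le d$ be the least index with $x_b\ge3\eta_by$. It exists because $3\eta_p\le1/d$ for all $p$. Put $m=\lfloor x_n/x_b\rfloor-1\ge0$ and $z=R_{b,m}^{-1}x$. Then $x_b\le z_n<2x_b$, so $y\le s(z)\le3y$, and $\hat z$ lies in the set \eqref{eq:region}. Hence $\hat z$ lies in one of the half balls. Lemma~\ref{lem:step}(a) gives a matrix $M$ such that $M^{-1}z$, once normalized, again satisfies the hypothesis. Repeat this step.

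If $b_k>1$, then $x^{(k+1)}_1=x^{(k)}_1>0$, while $s(x^{(k+1)})\le s(x^{(k)})/2$. This cannot hold for all large $k$.
\end{proof}

Let $\sigma_k$ be the substitution $j\mapsto\chr(M_ke_j)$. Let $\nu_k$ send the letter $b_k$ to the word $b_kn^{m_k}$ and fix the other letters. Put
\[
\tau_k=\nu_k\circ\sigma_k,\qquad\tau_{<k}=\tau_0\circ\dots\circ\tau_{k-1},\qquad A_{<k}=A_0\cdots A_{k-1}.
\]
Then $\ab(\tau_k(u))=A_k\ab(u)$. By the definition of a $b$-matrix,
\begin{equation}\label{eq:first}
\text{$\tau_k(j)$ begins with $\min(j,b_k)$, and all its other letters are at least $b_k$.}
\end{equation}
So the words $\tau_k\circ\dots\circ\tau_K(1)$ converge, as $K\to\infty$, to an infinite word $w^{(k)}$. We have $w^{(k)}=\tau_k(w^{(k+1)})$.

\section{Continued fractions: Complexity and balance}\label{sec:balance}

In this section and the next, fix an expansion of $x\in\Delta$ and write $w=w^{(0)}$. All results apply to every $w^{(k)}$, with the same constants. Let $\ell^{(k)}_p$ be the length of $\tau_{<k}(p)$, and let $T_k=\min_p\ell^{(k)}_p$. Note that $\ell^{(k)}\cdot x^{(k)}=1$.

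\subsection{Complexity}
\begin{lem}\label{lem:lengths}
We have $T_{k+1}\ge2T_k$ and $\max_p\ell^{(k)}_p\le2LT_k$.
\end{lem}

\begin{proof}
Let $J$ be the set of positive rows of $M_k$, and let $U\ge2T_k$ be the total length of the words $\tau_{<k}(\nu_k(p))$ with $p\in J$. Each $\sigma_k(j)$ contains all letters of $J$ and at most one occurrence of a letter outside $J$. So
\[
U\le\ell^{(k+1)}_j\le LU+\max_p\ell^{(k)}_p.
\]
By induction, the right side is at most $LU+2LT_k\le2LU$.
\end{proof}

\begin{prop}\label{prop:complexity}
The word $w$ has at most $CN$ factors of length $N\ge1$.
\end{prop}

\begin{proof}
Choose $k$ with $T_k\le N<T_{k+1}$. Every factor of length $N$ occurs in one of the $n^2$ words $\tau_{<k+1}(ij)$. Such a word is a concatenation of at most $4L$ pieces. Each piece is a power of some $\tau_{<k}(p)$, a word of length at most $2LN$. So a piece contains at most $2LN$ distinct factors of length $N$. At most $N$ further factors cross each boundary between pieces.
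\end{proof}

\subsection{The potential}
Define
\[
\kappa^{(k)}_{pq}=\dist\bigl(\tau_{<k}(pq),\tau_{<k}(qp)\bigr),\qquad
a^{(k)}_p=\sum_q\kappa^{(k)}_{pq}x^{(k)}_q,\qquad
\Phi_k=\sum_pc_p(x^{(k)})\,a^{(k)}_p.
\]
Clearly $\sum_pa^{(k)}_p\le\Phi_k$ and $\Phi_0\le C$.

\begin{lem}\label{lem:potential}
For every $k$,
\begin{equation}\label{eq:drop}
\sum_{p<b_k}\hat z^{(k)}_pa^{(k)}_p+\sum_{p\ge b_k}a^{(k)}_p\le\Phi_k-\Phi_{k+1}.
\end{equation}
If $b_k=1$, then $\Phi_{k+1}\le\Phi_k/2$. In particular $\Phi_k\to0$.
\end{lem}

\begin{proof}
We omit the index $k$. Let $\kappa'_{pq}$ be defined like $\kappa_{pq}$, but for the substitution $\tau_{<k}\circ\nu_k$. Then $\kappa'_{pq}=\kappa_{pq}$ for $p,q\ne b$, and \eqref{eq:subadd} gives $\kappa'_{pb}\le\kappa_{pb}+m\kappa_{pn}$ for $p\ne b$. Since $x=z+mz_be_n$, we get
\[
\sum_q\kappa'_{pq}z_q\le a_p\qquad\text{for }p\ne b.
\]
By \eqref{eq:subadd} and Lemma~\ref{lem:chr},
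\[
\kappa^{(k+1)}_{ij}\le\sum_{p<q}\bigl|M_{pi}M_{qj}-M_{pj}M_{qi}\bigr|\,\kappa'_{pq}.
\]
Multiply by $c_i(x^{(k+1)})x^{(k+1)}_j$, sum over $i\ne j$, and apply \eqref{eq:key}. As $c^b_b=0$, this gives
\[
\Phi_{k+1}\le\sum_pc^b_p(z)\sum_q\kappa'_{pq}z_q\le\sum_pc^b_p(z)\,a_p.
\]
For $p<b$ we have $\hat x_p\le\hat z_p$, so $c_p(x)-c^b_p(z)\ge\frac14W^p\sqrt{\hat z_p}\ge\hat z_p$. For $p\ge b$ we have $c^b_p(z)\le c_p(x)/2$ and $c_p(x)\ge2$. Both claims follow.
\end{proof}

\subsection{Balance}
For $v\in\R^n$ put $D(v)=v-s(v)x$. For a word $u$ put $D(u)=D(\ab(u))$.

\begin{prop}\label{prop:balance}
We have $\|D(\tau_{<k}(p))\|\le a^{(k)}_p$. Moreover, $\|D(u)\|\le C$ for every factor $u$ of any word $\tau_{<k}(p)$, and hence for every factor of $w$.
\end{prop}

\begin{proof}
Let $g_p=A_{<k}e_p$. Since $\sum_qx^{(k)}_qg_q=x$, the $i$-th coordinate of $D(g_p)$ equals
\[
\sum_qx^{(k)}_q\bigl(s(g_q)(g_p)_i-s(g_p)(g_q)_i\bigr)=\sum_qx^{(k)}_q\sum_j(g_p\wedge g_q)_{ij}.
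\]
By Lemma~\ref{lem:chr}, its absolute value is at most $a^{(k)}_p$. This is the first claim.

Let $u$ be a proper suffix of some $\tau_k(j)$. We omit the index $k$ from $a,b,m,z$. By \eqref{eq:first},
\[
\|D(\tau_{<k}(u))\|\le L\sum_{p\ge b}a_p+Lm\|D(g_n)\|.
\]
We have $\sum_px^{(k)}_pD(g_p)=0$ and $mz_b\le x^{(k)}_n$. With \eqref{eq:zb}, this gives
\[
m\|D(g_n)\|\le\sum_{p<n}\frac{z_p}{z_b}\,a_p\le L\sum_{p<n}\hat z_pa_p.
\]
So \eqref{eq:drop} yields $\|D(\tau_{<k}(u))\|\le C(\Phi_k-\Phi_{k+1})$.

A proper suffix of $\tau_{<K}(p)$ has the form $u_0\,\tau_{<1}(u_1)\cdots\tau_{<K-1}(u_{K-1})$, where each $u_k$ is a proper, possibly empty, suffix of some $\tau_k(j)$. By telescoping, $\|D\|\le C\Phi_0$ on this suffix. The same bound holds for the whole word, by the first claim. Finally, the content of a factor is the difference of the contents of two suffixes.
\end{proof}

\begin{cor}\label{cor:basic}
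The coordinates of $x$ are linearly independent over $\Q$, and $w$ is uniformly recurrent. For every factor $u$ there is $\mu_u$ such that every factor of length $N$ contains $\mu_uN+O(1)$ occurrences of $u$. The implied constant here may depend on $u$ and on the expansion.
\end{cor}

\begin{proof}
Let $\xi$ be an integer linear form with $\xi(x)=0$. Then the integers $\xi(A_{<k}e_p)=\xi(D(A_{<k}e_p))$ tend to $0$, so they vanish for large $k$. Hence $\xi=0$.

In particular, every $x^{(k)}$ is positive. By Proposition~\ref{prop:balance}, the letter $1$ occurs in $w^{(k)}$ with bounded gaps. So the prefix $\tau_{<k}(1)$ occurs in $w$ with bounded gaps, and $w$ is uniformly recurrent.

Choose $k$ with $b_k=1$ and $T_k\ge|u|$. By \eqref{eq:first}, all words $\tau_{<k+1}(j)$ begin with $\tau_{<k}(1)$. So in $w=\tau_{<k+1}(w^{(k+1)})$, the number of occurrences of $u$ starting in a block $\tau_{<k+1}(j)$ depends only on $j$. Up to bounded errors, both the length of a factor and its number of occurrences of $u$ are thus linear functions of the content of a factor of $w^{(k+1)}$. Apply Proposition~\ref{prop:balance} to $w^{(k+1)}$.
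\end{proof}

\section{Natural codings}\label{sec:coding}

Let $X_k$ be the set of bi-infinite words whose factors occur in $w^{(k)}$, and let $X=X_0$. These subshifts are minimal by Corollary~\ref{cor:basic}.

\begin{fact}[{Gottschalk--Hedlund, \cite[Theorem 14.11]{GH}}]
Let $S$ be a minimal homeomorphism of a compact metric space, and let $g$ be a continuous real function whose ergodic sums are uniformly bounded. Then $g=\psi\circ S-\psi$ for a continuous $\psi$.
\end{fact}

By Proposition~\ref{prop:balance}, there are continuous maps $\psi_k:X_k\to E$ with
\[
\psi_k(Sy)=\psi_k(y)+e_{y_0}-\hat x^{(k)}.
\]
Since orbits are dense, $\psi_k(X_k)$ has diameter at most $C$. Let $\psi=\psi_0$, and let $\varphi$ be its reduction to the torus $E/(E\cap\Z^n)$. The map $\varphi$ sends the shift to the translation by $e_n-x$. This translation is minimal by Corollary~\ref{cor:basic}, so $\varphi$ is onto.

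\begin{thm}\label{th:injective}
Almost every point of $E/(E\cap\Z^n)$ has exactly one preimage under $\varphi$.
\end{thm}

\subsection{Paths over one point}
Fix $h\in E$, and let $Y$ be the fibre of $\varphi$ over the class of $h$. To $y\in Y$ attach the path
\[
P_y(t)=\psi(S^ty)-h+tx\in\Z^n\qquad(t\in\Z).
\]
It satisfies $s(P_y(t))=t$ and $P_y(t+1)-P_y(t)=e_{y_t}$.

Fix $k$. By compactness, $y$ is a shift of $\tau_{<k}(\tilde y)$ for some $\tilde y\in X_k$. Choose such a decomposition of $y$ into blocks. Take the vertices of $P_y$ at which a block begins, and apply the integer matrix $A_{<k}^{-1}$ to them. This gives a path $Q_y$ in $\Z^n$ whose steps spell $\tilde y$. We index it so that $s(Q_y(t))=t$. The block with initial vertex $Q_y(t)$ begins at position $\ell^{(k)}\cdot Q_y(t)$ of $y$.

\begin{lem}\label{lem:near}
For $y,y'\in Y$ and $t\in\Z$ we have $\|Q_y(t)-Q_{y'}(t)\|\le C$.
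\end{lem}

\begin{proof}
The linear map $D_k=D\circ A_{<k}$ has kernel $\R x^{(k)}$, so it is injective on $E$. The function $\psi\circ\tau_{<k}-D_k\circ\psi_k$ on $X_k$ is continuous and shift invariant, hence constant. Since $D(P_y(t))=\psi(S^ty)-h$, it follows that
\[
D_k\bigl(Q_y(t)-Q_{y'}(t)\bigr)=D_k(v-v')\qquad\text{for some }v,v'\in\psi_k(X_k).
\]
Both arguments lie in $E$, so they are equal.
\end{proof}

\begin{lem}\label{lem:finite}
The fibre $Y$ is finite.
\end{lem}

\begin{proof}
Let $Q_y(t_y)$ be the initial vertex of the block of $y$ that contains position $0$. By Lemmas~\ref{lem:lengths} and~\ref{lem:near}, we have $\ell^{(k)}\cdot Q_{y'}(t_y)=O(T_k)$. All blocks have length at least $T_k$, so $t_{y'}-t_y=O(1)$. Hence $Q_{y'}(t_{y'})$ takes at most $C$ values as $y'$ ranges over $Y$. This vertex, together with the letters of its block and of the two adjacent blocks, determines $y'$ on $[-T_k,T_k]$. So the words in $Y$ have at most $C$ restrictions to that interval. Let $k\to\infty$.
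\end{proof}

\begin{lem}\label{lem:density}
For $y,y'\in Y$, the set $\{t\ge0:y_t\ne y'_t\}$ has density zero.
\end{lem}

\begin{proof}
Take the portions of $Q_y$ and $Q_{y'}$ with $0\le t\le N$. By Lemma~\ref{lem:near}, we can add $O(1)$ steps at both ends so that they have the same endpoints. They then spell words $u,u'$ that satisfy the hypothesis of Lemma~\ref{lem:close} with $K=O(1)$. Their content is $N\hat x^{(k)}+O(1)$.

Put $N'=N/s(x^{(k)})$, and write $O_k(1)$ for quantities bounded independently of $N$. The words $\tau_{<k}(u)$ and $\tau_{<k}(u')$ have length $N'+O_k(1)$. By \eqref{eq:subadd} and Lemma~\ref{lem:close},
\[
\dist\bigl(\tau_{<k}(u),\tau_{<k}(u')\bigr)\le CN'\sum_{p<q}\bigl(x^{(k)}_p+x^{(k)}_q\bigr)\kappa^{(k)}_{pq}+O_k(1)\le CN'\Phi_k+O_k(1).
\]
Traced from a common starting point, these two words follow $P_y$ and $P_{y'}$ on $[0,N']$, up to $O_k(1)$ steps at the ends. A swap of adjacent letters changes only one vertex of a path. So the set of $t\ge0$ with $P_y(t)\ne P_{y'}(t)$ has upper density at most $C\Phi_k$. The paths $P_y,P_{y'}$ do not depend on $k$, and $\Phi_k\to0$.
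\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:injective}]
Let $B$ be the closed set of points whose fibre contains two words that differ at position $0$. By Lemmas~\ref{lem:finite} and~\ref{lem:density}, every forward orbit visits $B$ with density zero. By the ergodic theorem, $B$ is null. Every point with two preimages lies in one of countably many translates of $B$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:coding}}\label{ss:proofcoding}
The cube $[0,1]^d$ is the union of $d!$ unimodular simplices, given by the orderings of the coordinates. Let $\omega_1,\dots,\omega_n\in\{0,1\}^d$ be the vertices of one of them, in any order. Given an expansion of $x$, put
\begin{equation}\label{eq:f}
\alpha=\sum_jx_j\omega_j,\qquad f(t)=\omega_{w_0}+\dots+\omega_{w_{t-1}}.
\end{equation}
The vectors $(1,\alpha)$ and $x$ differ by a unimodular matrix. So $\alpha$ is totally irrational by Corollary~\ref{cor:basic}. By Proposition~\ref{prop:exist}, every totally irrational $\alpha$ arises in this way: choose the simplex containing it, and list last the vertex with the largest barycentric coordinate.

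Identify the letter $j$ with $\omega_j$. Then (i) and (ii) follow from Propositions~\ref{prop:balance} and~\ref{prop:complexity}. The map $v\mapsto-\sum_jv_j\omega_j$ takes $E$ onto $\R^d$ and $E\cap\Z^n$ onto $\Z^d$. Let $\pi$ be its composition with $\psi$. Then (iii) follows from Corollary~\ref{cor:basic} and Theorem~\ref{th:injective}.

For (iv), let $G$ be the set of $y\in X$ that are alone in their fibres. It is nonempty and invariant, hence dense. Let $y\in G\cap[u]$. By compactness, if $h$ is close to $\pi(y)$, then every $y'$ with $\pi(y')\equiv h\pmod{\Z^d}$ is close to $y$. This forces $y'\in[u]$ and $\pi(y')=h$. So $\pi(y)$ is an interior point of $\pi([u])$. It follows that the compact set $\pi([u])$ has dense interior, and that its boundary lies over the null set of points with several preimages. For $y\in G$, the orbit of $\pi(y)$ in $\T^d$ visits the image of $\pi([u])$ exactly at the occurrences of $u$ in $y$. Now apply Corollary~\ref{cor:basic}; by the ergodic theorem, $\mu_u$ is the volume of this image. \qed

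\section{Ostrowski representation: Decidability}\label{sec:decidability}

We code a directive sequence by an infinite word over a finite alphabet. Its $k$-th \emph{block} consists of the symbol $(b_k,M_k,O_k)\in\TT$, followed by the binary expansion of $m_k$. A relation on infinite words is \emph{regular} if a B\"uchi automaton recognizes it, reading all arguments in parallel.

\begin{fact}[B\"uchi \cite{Buc}]\label{f:buchi}
Regular relations are effectively closed under Boolean operations and projections, and their emptiness is decidable. Every nonempty regular set contains an ultimately periodic word.
\end{fact}

\subsection{A regular set of expansions}
The condition $\hat z^{(k)}\in O_k$ depends on the whole future of the sequence. We replace it by a condition that looks only boundedly far ahead.

\begin{lem}\label{lem:regular}
There is a regular set $\mathcal D$ of codes of expansions which contains every expansion given by Proposition~\ref{prop:exist}.
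\end{lem}

\begin{proof}
Fix a large integer $H$. Given a directive sequence and an index $k$, let $j$ be the least index with $k<j<k+H$ and $m_j\ge H$, and put
\[
\Omega=\{v\in\R^n_{\ge0}:v_1+\dots+v_d\le(L/H)\,v_n\}.
\]
If there is no such index, put $j=k+H$ and $\Omega=\R^n_{\ge0}$. Let $B=M_kA_{k+1}\cdots A_{j-1}$. Let $\mathcal D$ consist of the sequences in which $b_k=1$ infinitely often and
\begin{equation}\label{eq:look}
B\Omega\cap\Delta\subseteq O_k\qquad\text{for every }k.
\end{equation}
For a given $k$, this condition depends only on the symbols from $\TT$ and the numbers $\min(m_i,H)$ in $H$ consecutive blocks. So $\mathcal D$ is regular.

For any directive sequence, compactness gives $x\in\Delta$ that lies in all cones $A_{<k}\R^n_{\ge0}$. Then all $x^{(k)}$ and $z^{(k)}$ are nonnegative. By \eqref{eq:zb}, which uses only nonnegativity, we have $x^{(j)}\in\Omega$. Hence $z^{(k)}=Bx^{(j)}\in B\Omega$. So every member of $\mathcal D$ is an expansion.

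Conversely, take an expansion from Proposition~\ref{prop:exist}. It suffices to show that $B\Omega\cap\Delta$ has diameter less than $\varepsilon_0$. Apply Section~\ref{sec:balance} to the tail from $k$, with $m_k$ replaced by $0$. If $j=k+H$, the columns of $B$ have sums at least $2^H$ and lie within distance $C$ of the line $\R z^{(k)}$. The diameter is then $O(2^{-H})$. If $j<k+H$, the column sums of $B$ differ by factors of at most $2L$. So every point of $B\Omega\cap\Delta$ is within $O(1/H)$ of $\widehat{Be_n}$. Thus a large $H$, depending only on $d$, works.
\end{proof}

\subsection{Representing integers}
Fix an expansion, and let $t\in\N$. Put $t_0=t$. Let $t_{k+1}$ be the position of the letter of $w^{(k+1)}$ whose image under $\tau_k$ covers position $t_k$ of $w^{(k)}$. The $k$-th \emph{digit} of $t$ is the triple $(j_k,i_k,r_k)$ defined as follows. The letter $j_k$ is the letter of $w^{(k)}$ at position $t_k$. It sits at place $r_k$ in the $\nu_k$-image of the letter at place $i_k$ of $\sigma_k(j_{k+1})$. Places are numbered from $0$.

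Write $p$ for the letter at place $i_k$ of $\sigma_k(j_{k+1})$. The digits satisfy
\[
\bigl(r_k=0\text{ and }j_k=p\bigr)\quad\text{or}\quad\bigl(p=b_k,\ 1\le r_k\le m_k\text{ and }j_k=n\bigr),
\]
and they equal $(1,0,0)$ for large $k$. Conversely, every such digit sequence describes a unique $t$. We call it the \emph{Ostrowski representation} of $t$. We write the $k$-th digit underneath the $k$-th block of the code, with $r_k$ in binary. The set of pairs formed by a code in $\mathcal D$ and an Ostrowski representation is regular. The letter $w_t=j_0$ is part of the first digit.

Let $P_k(t)$ be the content of the prefix of $w^{(k)}$ of length $t_k$. Then
\begin{equation}\label{eq:horner}
P_k(t)=A_kP_{k+1}(t)+\delta_k(t),
\end{equation}
where $\delta_k(t)$ is the content of the prefix of $\tau_k(j_{k+1})$ specified by $(i_k,r_k)$. Once we know the symbol from $\TT$, the numbers $j_{k+1}$ and $i_k$, and whether $r_k=0$, the vector $\delta_k(t)$ is a fixed affine function of $(m_k,r_k)$.

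\begin{prop}\label{prop:adder}
There is one B\"uchi automaton which reads a code in $\mathcal D$ and the Ostrowski representations of $t,t',t''$, and accepts if and only if $t+t'=t''$. In that case $P_0(t)+P_0(t')-P_0(t'')$ has norm at most $C$, and the automaton can also test its value.
\end{prop}

\begin{proof}
Put $\gamma_k=P_k(t)+P_k(t')-P_k(t'')$. By \eqref{eq:horner}, this is the unique eventually zero sequence with
\begin{equation}\label{eq:carry}
\gamma_k=A_k\gamma_{k+1}+\delta_k(t)+\delta_k(t')-\delta_k(t'').
\end{equation}
Also $t+t'=t''$ if and only if $s(\gamma_0)=0$.

Suppose $t+t'=t''$. Since $0\le t-\ell^{(k)}\cdot P_k(t)<2LT_k$, we have $\ell^{(k)}\cdot\gamma_k=O(T_k)$. By Proposition~\ref{prop:balance}, $\gamma_k=s(\gamma_k)\hat x^{(k)}+O(1)$. As $\ell^{(k)}\cdot\hat x^{(k)}\ge T_k$, it follows that $s(\gamma_k)=O(1)$. Hence $\|\gamma_k\|\le C$.

The automaton guesses integer vectors $\gamma_k$ of norm at most $C$. It checks that they are eventually zero, that $s(\gamma_0)=0$, and that \eqref{eq:carry} holds. Given the guesses, \eqref{eq:carry} is one of finitely many systems of linear equations in the four binary numbers $m_k,r_k,r'_k,r''_k$ of block $k$. A finite automaton can verify such a system.
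\end{proof}

\subsection{Proof of Theorem~\ref{th:decidable}}
Let $\FF_d$ consist of the roundings \eqref{eq:f}, for all codes in $\mathcal D$ and all of the finitely many choices of $(\omega_1,\dots,\omega_n)$. Parts (a) and (b) follow from Lemma~\ref{lem:regular} and \S\ref{ss:proofcoding}.

For (c), fix the $\omega_j$. We represent the sort $\N_0$ by Ostrowski representations. Addition, order and the letters of $w$ are regular, uniformly in the code. Each $f_i$ has increments $0$ and $1$ and is onto, so we represent an element of $\N_i$ by any of its preimages. For a fixed integer $c$, the relation $f_i(t)-f_i(t')=c$ is first-order definable from the order and the letters. For $c=0$ this is equality in $\N_i$. Next, $f_i(t)+f_i(t')=f_i(t'')$ holds if and only if
\[
f_i(t'')-f_i(t+t')=f_i(t)+f_i(t')-f_i(t+t').
\]
By Proposition~\ref{prop:adder}, the right side takes boundedly many values, each on a regular set. So addition in $\N_i$ is regular as well.

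All these automata depend only on $d$. By Fact~\ref{f:buchi}, from a given sentence we can compute an automaton for the set of codes in $\mathcal D$ for which it fails, and test this set for emptiness. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) Extend $w$ to a word $y\in X$. Then $t\alpha-f(t)=\pi(S^ty)-\pi(y)$. By uniform continuity, there is $r$ such that $y_{t-r}\cdots y_{t+r}$ determines this vector up to an error $\varepsilon$. Add to $f(t)$ an integer vector nearest to the resulting estimate. The finitely many $t<r$ are treated one by one.

(b) By Fact~\ref{f:buchi}, the sentence holds for an ultimately periodic code. The set consisting of this code alone is regular, so the complete theory is decidable. The vector $\hat x^{(k)}$ is the vector of letter frequencies of $w^{(k)}$, and so it is eventually periodic in $k$. Hence, for large $k$, it is a positive eigenvector of the product of the matrices over one period. This product is primitive by Proposition~\ref{prop:balance}. So its eigenvalue $\lambda$ is simple, and $\hat x^{(k)}\in\Q(\lambda)^n$. Thus the $n$ independent numbers $1,\alpha_1,\dots,\alpha_d$ lie in $\Q(\lambda)$, which has degree at most $n$.

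Every prefix of a code in $\mathcal D$ extends to an ultimately periodic code in $\mathcal D$. If two expansions share their first $k$ terms, then their frequency vectors are within $O(2^{-k})$, by Lemma~\ref{lem:lengths} and Proposition~\ref{prop:balance}. This proves density.
\end{proof}

\section{Final remarks and open problems}

\subsection{}
The set $\TT$ comes from a compactness argument, and we have not estimated the constant in Theorem~\ref{th:coding}. A word on $d+1$ letters with rationally independent letter frequencies has at least $dN+1$ factors of length $N$, see~\cite{Tij}. For $d=2$, this bound is attained by natural codings of almost all translations~\cite{BST,PN}.

\begin{question}
Does every minimal translation of $\T^d$ have a natural coding with exactly $dN+1$ factors of length $N$?
\end{question}

\subsection{}\label{ss:onesort}
In~\cite{HNP}, multiplication by $\alpha$ can be iterated. A single-sorted rounding $f:\N\to\N$ of slope $\alpha$ likewise gives roundings of all powers of $\alpha$. For transcendental $\alpha$ this involves infinitely many independent scalars, and our construction does not apply.

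\begin{question}
Is there a rounding $f:\N\to\N$ of transcendental slope such that the single-sorted structure $(\N,+,f)$ has a decidable theory?
\end{question}

\begin{thebibliography}{BST2}

\bibitem[BSS]{BSS}
A.~Baranwal, L.~Schaeffer and J.~Shallit, Ostrowski-automatic sequences: theory and applications, \emph{Theoret.\ Comput.\ Sci.}~\textbf{858} (2021), 122--142.

\bibitem[BST1]{BST}
V.~Berth\'e, W.~Steiner and J.~M.~Thuswaldner, Multidimensional continued fractions and symbolic codings of toral translations, \emph{J.~Eur.\ Math.\ Soc.}~\textbf{25} (2023), 4997--5057.

\bibitem[BST2]{BST2}
V.~Berth\'e, W.~Steiner and J.~M.~Thuswaldner, On the second Lyapunov exponent of some multidimensional continued fraction algorithms, \emph{Math.\ Comp.}~\textbf{90} (2021), 883--905.

\bibitem[BH]{BH}
V.~Bruy\`ere and G.~Hansel, Bertrand numeration systems and recognizability, \emph{Theoret.\ Comput.\ Sci.}~\textbf{181} (1997), 17--43.

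\bibitem[B\"uc]{Buc}
J.~R.~B\"uchi, On a decision method in restricted second order arithmetic, in \emph{Logic, Methodology and Philosophy of Science}, Stanford Univ.\ Press, 1962, 1--11.

\bibitem[CFZ]{CFZ}
J.~Cassaigne, S.~Ferenczi and L.~Q.~Zamboni, Imbalances in Arnoux--Rauzy sequences, \emph{Ann.\ Inst.\ Fourier}~\textbf{50} (2000), 1265--1276.

\bibitem[C1]{Ch1}
N.~Chevallier, Coding of a translation of the two-dimensional torus, \emph{Monatsh.\ Math.}~\textbf{157} (2009), 101--130.

\bibitem[C2]{Ch2}
N.~Chevallier, Best simultaneous Diophantine approximations and multidimensional continued fraction expansions, \emph{Mosc.\ J.\ Comb.\ Number Theory}~\textbf{3} (2013), 3--56.

\bibitem[DT]{DT}
J.-M.~Dumont and A.~Thomas, Syst\`emes de num\'eration et fonctions fractales relatifs aux substitutions, \emph{Theoret.\ Comput.\ Sci.}~\textbf{65} (1989), 153--169.

\bibitem[Ful]{Ful}
W.~Fulton, \emph{Introduction to toric varieties}, Princeton Univ.\ Press, 1993.

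\bibitem[GH]{GH}
W.~H.~Gottschalk and G.~A.~Hedlund, \emph{Topological dynamics}, AMS, Providence, RI, 1955.

\bibitem[Hie]{Hie}
P.~Hieronymi, Expansions of the ordered additive group of real numbers by two discrete subgroups, \emph{J.~Symb.\ Log.}~\textbf{81} (2016), 1007--1027.

\bibitem[H+]{HMO}
P.~Hieronymi, D.~Ma, R.~Oei, L.~Schaeffer, C.~Schulz and J.~Shallit, Decidability for Sturmian words, \emph{Log.\ Methods Comput.\ Sci.}~\textbf{20} (2024), no.~3.

\bibitem[HNP]{HNP}
P.~Hieronymi, D.~Nguyen and I.~Pak, Presburger arithmetic with algebraic scalar multiplications, \emph{Log.\ Methods Comput.\ Sci.}~\textbf{17} (2021), no.~3, 4:1--4:34.

\bibitem[HTy]{HTy}
P.~Hieronymi and M.~Tychonievich, Interpreting the projective hierarchy in expansions of the real line, \emph{Proc.\ Amer.\ Math.\ Soc.}~\textbf{142} (2014), 3259--3267.

\bibitem[Lag]{Lag}
J.~C.~Lagarias, The quality of the Diophantine approximations found by the Jacobi--Perron algorithm and related algorithms, \emph{Monatsh.\ Math.}~\textbf{115} (1993), 299--328.

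\bibitem[LLL]{LLL}
A.~K.~Lenstra, H.~W.~Lenstra and L.~Lov\'asz, Factoring polynomials with rational coefficients, \emph{Math.\ Ann.}~\textbf{261} (1982), 515--534.

\bibitem[PN]{PN}
N.~Pytheas Fogg and C.~No\^us, Symbolic coding of linear complexity for generic translations of the torus, using continued fractions, \emph{J.~Mod.\ Dyn.}~\textbf{20} (2024).

\bibitem[Rau]{Rau}
G.~Rauzy, Nombres alg\'ebriques et substitutions, \emph{Bull.\ Soc.\ Math.\ France}~\textbf{110} (1982), 147--178.

\bibitem[SS]{SS}
V.~F.~Sirvent and B.~Solomyak, Pure discrete spectrum for one-dimensional substitution systems of Pisot type, \emph{Canad.\ Math.\ Bull.}~\textbf{45} (2002), 697--710.

\bibitem[Tij]{Tij}
R.~Tijdeman, On the minimal complexity of infinite words, \emph{Indag.\ Math.}~\textbf{10} (1999), 123--129.

\end{thebibliography}
\end{document}
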